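# Reduced norms on arithmetic surfaces and a Mordell–Weil theorem for Severi–Brauer fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the function field of a curve over a number field or a $p$-adic field, and let $A$ be any central simple $F$-algebra. We prove that $f\in F^*$ is a reduced norm from $A$ if and only if $(f)\cup[A]=0$. This proves Colliot-Thélène's 1986 Hasse principle conjecture for all groups $\mathrm{SL}_1(A)$. We deduce that the Chow group of zero-cycles of every Severi–Brauer fibration over a curve over a number field is finitely generated. For smooth fibrations we prove the same for $K_0$ and $CH^3$. There is no restriction on the index, the ramification or the real places.

## 1. Introduction

The conjectures of Bass and Bloch predict that $K_0$ and the Chow groups of a smooth projective variety over a number field are finitely generated. For Severi–Brauer fibrations over curves, the known results on zero-cycles require squarefree index. They rest on the Merkurjev–Suslin description of reduced norms, which fails for other indices, even over some fields of cohomological dimension 3 (Merkurjev; see [CPS, Remark 5.1]). We show that it holds for every index over the fields that occur in this problem.

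**Theorem A.** *Let $k$ be a global field or a nonarchimedean local field, and let $F/k$ be a finitely generated extension of transcendence degree one. Let $A$ be a central simple $F$-algebra whose index $n$ is invertible in $k$. Then the map*
$$F^*/\mathrm{Nrd}(A^*)\longrightarrow H^3(F,\mu_n^{\otimes2}),\qquad f\longmapsto (f)\cup[A],$$
*is injective.*

Thus the Rost invariant of $\mathrm{SL}_1(A)$ is injective. In particular Suslin's conjecture [Su, 24.6] on the kernel of $f\mapsto(f)\cup[A]$ holds for $A$.

**Theorem B.** *Let $C$ be a smooth, projective, geometrically integral curve over $k$. Let $A$ be any central simple algebra over $F=k(C)$, and let $f\in F^*$.*

1. *If $k$ is a number field and $f$ is a reduced norm over $k_v(C)$ for every place $v$ of $k$, then $f\in\mathrm{Nrd}(A^*)$.*
2. *If $k$ is $p$-adic and $f$ is a reduced norm over the completion of $F$ at every discrete valuation, then $f\in\mathrm{Nrd}(A^*)$.*

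Part 1 is the case $\mathrm{SL}_1(A)$ of Colliot-Thélène's conjecture on simply connected groups (appendix to [Ka86]; see [PP]). Part 2 is the same case of the conjecture of Colliot-Thélène, Parimala and Suresh [CPS].

**Theorem C.** *Let $C$ be a smooth, projective, geometrically integral curve over a number field $k$. Let $X$ be a smooth projective $k$-variety with a dominant morphism $q:X\to C$ whose generic fibre is the Severi–Brauer variety of an algebra $A$.*

1. *The group $CH_0(X/C)=\ker(q_*:CH_0(X)\to CH_0(C))$ is finite, and $CH_0(X)$ is finitely generated. The finiteness also holds for $p$-adic $k$.*
2. *For every Azumaya algebra $\mathcal A$ on a nonempty open set $U\subset C$, the group $K_0(U,\mathcal A)$ is finitely generated.*
3. *Suppose $X$ is a Severi–Brauer scheme over $C$. Then $K_0(X)$ is finitely generated. The group $CH^d(X)$ is finitely generated if $d\le3$, if $d=\dim X$, or if no prime smaller than $d$ divides $\mathrm{ind}\,A$.*

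I do not prove finite generation of $CH^d(X)$ in the remaining codimensions.

### Previous results

- For squarefree index, Theorem A holds over every field in which the index is invertible [MS82]. Theorem B then follows from Kato's work [Ka86].
- For local $k$ and index prime to the residue characteristic, Theorems A and B(2) are due to Parimala, Preeti and Suresh [PPS].
- Some algebras of index 4 can be treated with quadratic forms. See [HW, Example 1.1] for this and a survey.
- Gille [Gi] proved Colliot-Thélène's conjecture for constant groups over $k(t)$. Parimala and Preeti [PP] proved it for many constant groups over $k(C)$, assuming squarefree index in type A.
- Theorem C(1) is due to Gros [Gr] for conic bundles and to Frossard [Fr] for squarefree index.
- González-Avilés [GA] deduced finite generation of all Chow groups of Severi–Brauer schemes of prime degree. Codimension 2 is covered in general by [CR].

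To my knowledge, the statements for general index were open over global fields, as were Theorems A and B(2) over $p$-adic fields when $p$ divides the index.

### Method

As in [PPS], we write $f$, up to reduced norms, as the norm of an element $\mu$ of an extension of prime degree, with $(\mu)\cup[A]=0$. We do not ask this extension to lower the index of $A$. It only has to split one symbol $B$, and so no period–index bound for $F$ is needed.

We first prove the theorem over henselizations of $F$ (§§3–4). We then patch along a curve $t=0$ that contains all the ramification (§5). This lets us assume $f\equiv1$ modulo a power of $t$. Then $f$ is a reduced norm from $B$, and an approximation theorem (§6) gives $\mu\in B$ with $\mathrm{Nrd}\,\mu=f$ and $\mu\equiv1$. Kato's Hasse principle gives $(\mu)\cup[A]=0$.

## 2. Conventions and quoted results

Until §8, $\ell$ is a prime invertible in $k$, all Brauer classes are $\ell$-primary, and $H^3(K)=H^3(K,\mathbb Q_\ell/\mathbb Z_\ell(2))$. For $\alpha\in\mathrm{Br}(K)$, let $\mathrm{Nrd}(\alpha)\subset K^*$ be the group of reduced norms of any algebra in the class, and put
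$$\mathrm{Ro}(\alpha)=\{f\in K^*:(f)\cup\alpha=0\}\supset \mathrm{Nrd}(\alpha).$$

The group $\mathrm{Nrd}(\alpha)$ contains all $\mathrm{ind}(\alpha)$-th powers. It also contains $N_{L/K}\mathrm{Nrd}(\alpha_L)$ for finite $L/K$. So to prove $\mathrm{Ro}(\alpha)=\mathrm{Nrd}(\alpha)$ we may pass to an extension of degree prime to $\ell$. Reduced norms can be tested on primary components, so Theorem A amounts to this equality over $F$.

### Algebras

**(MS)** [MS82] The group $H^3(K,\mu_{\ell^r}^{\otimes2})$ is the $\ell^r$-torsion of $H^3(K)$. If $\mu_\ell\subset K$, then $\mathrm{Br}(K)[\ell]$ is generated by symbols $(a,b)$. If $\beta$ has index $\ell$, then $\mathrm{Ro}(\beta)=\mathrm{Nrd}(\beta)$.

**(W)** [Wa] For an algebra $B$ of prime degree, $SK_1(B)=0$.

**(L)** [Qu] Let $\mathcal A$ be an Azumaya algebra on a Dedekind scheme $U$, with generic fibre $A$. There is an exact sequence, compatible with flat base change,
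$$\bigoplus_xK_1(\mathcal A_x)\xrightarrow{i_*}K_1(U,\mathcal A)\to K_1(A)\to\bigoplus_xK_0(\mathcal A_x)\to K_0(U,\mathcal A)\to\mathbb Z.$$
Here $\mathcal A_x$ is the fibre at the closed point $x$. If we identify $K_0(\mathcal A_x)$ with $\mathrm{ind}(\mathcal A_x)\mathbb Z$, the boundary map is $\mathrm{div}\circ\mathrm{Nrd}$. In particular, a unit on $U$ that is a reduced norm from $A$ is the reduced norm of an element of $K_1(U,\mathcal A)$.

### Discretely valued fields

Let $K$ be the fraction field of an excellent henselian discrete valuation ring, with uniformizer $\pi$ and residue field $\kappa$. Unramified extensions are understood to have separable residue extension. Call a Brauer class *tame* if an unramified extension splits it. All $\ell$-primary classes are tame if $\ell\ne\mathrm{char}\,\kappa$.

**(D1)** [JW, §5] The tame classes are uniquely of the form $\omega+(\chi,\pi)$, with $\omega\in\mathrm{Br}(\kappa)$ and $\chi\in H^1(\kappa,\mathbb Q/\mathbb Z)$. Let $\kappa_\chi$ be the cyclic extension defined by $\chi$. The associated division algebra has ramification index $\mathrm{ord}\,\chi$ and degree $\mathrm{ord}\,\chi\cdot\mathrm{ind}(\omega_{\kappa_\chi})$. Hence the valuations of its reduced norms form the group $\mathrm{ind}(\omega_{\kappa_\chi})\mathbb Z$.

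**(D2)** [Ka79, §4, Lemma 5] If $\mathrm{char}\,\kappa=p$ and $[\kappa:\kappa^p]=p$, then a class of order $p$ that is not tame has index $p$. This is stated for complete $K$, but completion changes neither the index nor tameness.

**(D3)** [Ka79], [Ka80, §§3.1–3.2] Suppose $K$ is a *2-local field*, that is, $K$ is complete and $\kappa$ is a nonarchimedean local field. Then $H^3(K)\cong\mathbb Q_\ell/\mathbb Z_\ell$, compatibly with corestriction. The cup product embeds $\mathrm{Br}(K)\{\ell\}$ in $\mathrm{Hom}(K^*,\mathbb Q_\ell/\mathbb Z_\ell)$, and $\mathrm{Ro}(\alpha)=\mathrm{Nrd}(\alpha)$.

### Arithmetic surfaces

A *model* of $F$ is a regular integral scheme with function field $F$, projective and flat over the ring of integers of $k$. If $k$ is a global function field, we use its smooth projective curve as base.

A *place* of $F$ is a valuation $v$ whose residue field is algebraic over a finite field. If $k$ is local we also require $\mathcal O_k\subset\mathcal O_v$. A place has a centre on each model, which is a closed point. We write $F_v^h$ for the henselization.

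If $x$ is a prime divisor on a model, then $\kappa(x)$ is a global or local field. A *branch* $b=(x,w)$ consists of $x$ and a closed point $w$ of the normalization of the closure of $x$. It defines a place of rank two. We use the following results of Kato ([Ka82] and [Ka86, §1, Proposition 5.2, Theorems 0.7 and 0.8]). They include the case where $\ell$ is a residue characteristic.

**(K1)** There is a residue map $\partial_x:H^3(F_x^h)\to\mathrm{Br}(\kappa(x))\{\ell\}$, and likewise for unramified algebraic extensions of $F_x^h$. It commutes with such extensions, and is bijective when the residue field has no ordering. For $f=(-\pi)^mu$ with $u$ a unit,
$$\partial_x\big((f)\cup(\omega+(\chi,\pi))\big)=\pm m\omega\pm(\chi,\bar u).\tag{2.1}$$

Put $\mathrm{inv}_b=\mathrm{inv}_w\circ\partial_x$. Thus $\mathrm{inv}_b(\xi)=0$ if and only if $\xi$ vanishes over $F_b^h$.

**(K2)** A class $\xi\in H^3(F)$ has only finitely many nonzero residues on a model. At each closed point $P$, the sum of $\mathrm{inv}_b(\xi)$ over the branches at $P$ is zero.

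**(K3)** If $k$ has no real place and $\mathrm{inv}_b(\xi)=0$ for all branches of a model, then $\xi=0$.

**(K4)** If $k$ is a number field and $F=k(C)$ with $C$ geometrically integral, then $H^3(F)\to\prod_vH^3(k_v(C))$ is injective.

**Lemma 2.1.** *A class in $H^3(F)$ is zero if it vanishes over $F_v^h$ for every place $v$ and over every real closure of $F$.*

*Proof.* By (K3) we may assume that $k$ is a number field, algebraically closed in $F$. Places and orderings of $k_v(C)$ restrict to places and orderings of $F$. By (K3) the class vanishes over $k_v(C)$ for finite $v$.

The field $\mathbb C(C)$ has cohomological dimension 1. So its $H^3$ is zero, and every class in $H^3(\mathbb R(C))$ has the form $(-1,-1,a)$. If this vanishes at all orderings, then $a$ is a sum of two squares by Witt's theorem, and the class is zero. Now apply (K4). ∎

**Lemma 2.2.** *Let $(S,J)$ be a henselian pair and let $t\in J\cap nS$. For $N\ge3$, every element of $1+t^NS$ is the $n$-th power of an element of $1+t^{N-2}S$.*

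*Proof.* Write $t=nt'$. The equation $(1+nt^{N-2}y)^n=1+t^Nc$ follows from an equation $y+t^{N-2}y^2Q(y)=t'^2c$ with $Q\in S[y]$. The latter has a simple root modulo $J$. ∎

## 3. Henselizations at places

The places in this section need not be discrete.

**Lemma 3.1.** *For every place $v$, the group $H^3(F_v^h)[\ell]$ has order at most $\ell$.*

*Proof.* Take two classes $\xi_1,\xi_2$. After replacing $F$ by a finite subextension of $F_v^h$, we may assume that they come from $H^3(F)[\ell]$. Enlarging $k$ inside $F_v^h$, we may also assume that $k$ has no real place.

Choose a model on which the nonzero residues of both classes lie on a strict normal crossings divisor. Let $P$ be the centre of $v$. At most two branches at $P$ carry nonzero invariants, and by (K2) these are opposite. So some nontrivial $\mathbb F_\ell$-linear combination $\xi$ of $\xi_1,\xi_2$ has all its invariants at $P$ equal to zero. We show that $\xi$ vanishes over $F_v^h$.

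Let $P_1,\dots,P_m$ be the points at which $\xi$ has a nonzero invariant. They are crossing points of the divisor, and they differ from $P$. If $m=0$, then $\xi=0$ by (K3). Assume $m>0$.

We claim that, after any sequence of blow-ups at closed points, every branch with nonzero invariant lies over some $P_i$ and has residue field $\kappa(P_i)$. This holds initially. Suppose a new exceptional curve has a nonzero invariant at a point $Q$. By (K2), some old branch $b$ through $Q$ also has a nonzero invariant. So $Q$ lies over some $P_i$, and $\kappa(P_i)\subset\kappa(Q)\subset\kappa(b)=\kappa(P_i)$. This proves the claim.

Over the semilocal ring at $P,P_1,\dots,P_m$, choose a monic polynomial of degree $\ell$ that is irreducible modulo each $P_i$ and has a simple root modulo $P$. It defines a field extension $F'/F$ that embeds in $F_v^h$.

Let $b'$ be a branch on a model of $F'$. Its restriction $b$ to $F$ is a branch on some iterated blow-up of our model, by Zariski's theorem on divisorial valuations [Li, Theorem 8.3.26]. If $\mathrm{inv}_b(\xi)=0$, then $\xi$ vanishes over $F_b^h$, and hence over $(F')^h_{b'}$. Otherwise the claim shows that $(F')^h_{b'}/F_b^h$ is unramified of degree $\ell$, and so $\mathrm{inv}_{b'}(\xi)=\ell\,\mathrm{inv}_b(\xi)=0$. By (K3), $\xi_{F'}=0$. ∎

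**Lemma 3.2.** *Let $K=F_v^h$ and let $L/K$ have degree $\ell$. Then $\mathrm{cor}:H^3(L)\to H^3(K)$ is injective.*

*Proof.* Let $K'$ be the fixed field of a Sylow $\ell$-subgroup of the absolute Galois group of $K$. Then $L'=L\otimes_KK'$ is a field and $H^3(L)\to H^3(L')$ is injective. So it suffices to treat $\mathrm{cor}:H^3(L')[\ell]\to H^3(K')[\ell]$. Both groups have order at most $\ell$, by Lemma 3.1 and passage to the limit.

If the target is zero, then $\mathrm{cd}_\ell K'\le2$, because the Galois group of $K'$ is pro-$\ell$. The source is then zero too. Otherwise $\mathrm{cd}_\ell K'=3$, since $K$ contains a global or local field of $\ell$-dimension at most 2 over which it has transcendence degree one. Corestriction is surjective in the top degree [Se, I.3.3], so here it is bijective. ∎

**Proposition 3.3.** *Over $K=F_v^h$ we have $\mathrm{Ro}(\alpha)=\mathrm{Nrd}(\alpha)$ for every $\alpha$.*

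*Proof.* We first note that the kernel of a linear form $\varphi$ on a tensor product of two vector spaces is spanned by pure tensors. This is clear if $\varphi=0$. Otherwise choose $a,b$ with $\varphi(a\otimes b)=1$. The tensor product is spanned by $a\otimes b$ and tensors $a_0\otimes b$, $a\otimes b_0$, $a_0\otimes b_0$ with $\varphi(a_0\otimes b)=\varphi(a\otimes b_0)=0$. For $c=\varphi(a_0\otimes b_0)$ we have
$$a_0\otimes b_0-c\,a\otimes b=(a+a_0)\otimes(b_0-cb)-a\otimes b_0+c\,a_0\otimes b.$$
Each term on the right lies in the kernel, which proves the assertion.

We may assume $\mu_\ell\subset K$. We use induction on the order $\ell^e$ of $\alpha$, for all such fields $K$. Let $e\geq1$ and $f\in\mathrm{Ro}(\alpha)$. By Lemma 3.1, $\varphi(a\otimes b)=(f)\cup(a,b)$ is a linear form on $(K^*/K^{*\ell})^{\otimes2}$. By (MS) and the first paragraph,
$$\ell^{e-1}\alpha=\beta_1+\dots+\beta_r,$$
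where the $\beta_i$ are symbols and $(f)\cup\beta_i=0$ for each $i$.

If $\beta_1\neq0$, then (MS) gives $f=N_{L/K}(\lambda)$, where $L$ has degree $\ell$ and splits $\beta_1$. By Lemma 3.2 and the projection formula, $(\lambda)\cup\alpha_L=0$ and $(\lambda)\cup\beta_{i,L}=0$ for all $i$.

Repeat with $\beta_2,\dots,\beta_r$. We obtain a finite extension $E/K$ with $\ell^{e-1}\alpha_E=0$ and $f\in N_{E/K}\mathrm{Ro}(\alpha_E)$. The induction hypothesis applies over $E$. ∎

## 4. Discrete valuations

The next result is known for tame classes in the absence of real places, and for classes of period $p$ in residue characteristic $p$ [PPS], [Hu]. We need all cases.

**Proposition 4.1.** *Let $x$ be a prime divisor on a model of $F$. Over $K=F_x^h$ we have $\mathrm{Ro}(\alpha)=\mathrm{Nrd}(\alpha)$ for every $\alpha$.*

*Proof.* Put $\kappa=\kappa(x)$, and let $f=(-\pi)^mu\in\mathrm{Ro}(\alpha)$ with $u$ a unit.

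*The tame case.* Write $\alpha=\omega+(\chi,\pi)$. By (2.1), $m\omega_{\kappa_\chi}=0$. Period equals index over $\kappa_\chi$, so by (D1) some reduced norm has valuation $m$. We may therefore assume $f=u$.

Now $(\chi,\bar u)=0$. So $u=N_{K_\chi/K}(y)$ for a unit $y$ of the unramified extension $K_\chi$ defined by $\chi$. Over $K_\chi$ the class $\alpha$ equals $\omega$. By Hensel's lemma and the Hasse–Schilling–Maass theorem (or its local version), $y$ is a reduced norm provided that $\bar y$ is positive at every real place of $\kappa_\chi$ where $\omega$ is nonsplit.

Such a place lies over a real place $\rho$ of $\kappa$ that splits completely in $\kappa_\chi$. An ordering of $K$ lifting $\rho$ does not split $\alpha$, so $(u)\cup\alpha=0$ forces $\rho(\bar u)>0$. Thus the signs of $\bar y$ above $\rho$ have product $+1$. Let $\sigma$ generate $\mathrm{Gal}(K_\chi/K)$. By weak approximation we can make all these signs positive by multiplying $y$ by $\sigma(z)/z$ for a suitable unit $z$. Hence $u\in\mathrm{Nrd}(\alpha)$.

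*The wild case.* Now $\ell=p=\mathrm{char}\,\kappa$, the field $\kappa$ is a global function field, and $\mathrm{char}\,K=0$. We use induction on the least $j$ such that $p^j\alpha$ is tame. Let $j\geq1$. Call $f$ *generic* if $p\nmid m$ or $\bar u\notin\kappa^p$. The nongeneric elements form a subgroup of $K^*$.

We first show that $\mathrm{Nrd}(\alpha)$ contains a generic element. There is an algebraic extension of $K$ with the same value group and algebraically closed residue field. Its Brauer group is zero by Lang's theorem. So $\alpha$ has a finite splitting field $E$ of ramification index one. On units, $N_{E/K}$ reduces to the norm of the residue extension $\bar E/\kappa$.

Let $\kappa_s$ be the separable closure of $\kappa$ in $\bar E$. The norm $\bar E^*\to\kappa_s^*$ is bijective, since $\bar E=\kappa_s^{1/p^a}$ for some $a$. Some norm from $\kappa_s$ has valuation one at a place of $\kappa$ that splits completely in $\kappa_s$, so it is not a $p$-th power. This gives a generic reduced norm. Multiplying by it if necessary, we may assume that $f$ is generic.

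The groups $\mathrm{Br}(\kappa)\{p\}$ and $H^1(\kappa,\mathbb Q_p/\mathbb Z_p)$ are divisible, so the tame classes form a divisible group. Hence
$$p^{j-1}\alpha=\tau+\gamma,$$
where $\tau$ is tame and $\gamma$ is a class of order $p$ that is not tame.

The map $\tau'\mapsto\partial_x((f)\cup\tau')$, from tame classes killed by $p$ to $\mathrm{Br}(\kappa)[p]$, is onto. If $p\nmid m$, this is clear from (2.1). If $\bar u\notin\kappa^p$, then every class in $\mathrm{Br}(\kappa)[p]$ is split by $\kappa^{1/p}=\kappa(\bar u^{1/p})$, and so has the form $(\chi,\bar u)$ with $p\chi=0$ [GS, §9.1]. Since $\partial_x$ is injective, we may adjust $\tau$ and $\gamma$ so that $(f)\cup\gamma=0$.

By (D2), $\gamma$ has index $p$. By (MS), $f=N_{L/K}(\lambda)$ for a splitting field $L$ of $\gamma$ of degree $p$. As $\gamma$ is not tame, $L/K$ is not unramified. So its residue extension is trivial or purely inseparable.

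Each branch along $x$ therefore has a unique extension to $L$, and the corresponding extension of henselizations has degree $p$. By Lemma 3.2, $(\lambda)\cup\alpha_L$ has zero invariant at all these branches. Its residue is zero by the Hasse principle for the Brauer group, and so it is zero by (K1). Finally $p^{j-1}\alpha_L=\tau_L$ is tame, so $\lambda\in\mathrm{Nrd}(\alpha_L)$ by induction. ∎

The following fact also appears in [Ma]. We derive it from Kato's results by Wang's induction.

**Lemma 4.2.** *If $D$ is a central division algebra of $\ell$-power degree over a 2-local field $K$, then $SK_1(D)=0$.*

*Proof.* By (D1) and (D2), a class of order $\ell$ over a 2-local field has index $\ell$. By induction, period equals index. So by (D3), $K^*/\mathrm{Nrd}(D^*)$ is cyclic of order $\deg D$.

We use induction on $\deg D>1$. Let $a\in D^*$ have reduced norm 1. Since $SK_1(D)$ is $\ell$-primary, we may pass to an extension of degree prime to $\ell$. We may then assume that $a$ lies in a maximal subfield containing a cyclic extension $L/K$ of degree $\ell$. Let $\sigma$ generate its Galois group, and let $D'$ be the centralizer of $L$.

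Under (D3), restriction from $K$ to $L$ is multiplication by $\ell$ on $H^3$. So the image of $K^*$ in $L^*/\mathrm{Nrd}(D'^*)$ has order $\deg D/\ell=\deg D'$. Thus $L^*=K^*\,\mathrm{Nrd}(D'^*)$.

By Hilbert 90 we can now write $\mathrm{Nrd}_{D'}(a)=\sigma(y)/y$ with $y=\mathrm{Nrd}_{D'}(b)$. Choose $g\in D^*$ inducing $\sigma$ on $L$ by conjugation. Then $a\,(gbg^{-1}b^{-1})^{-1}$ lies in $D'$ and has reduced norm 1 there. By induction it is a product of commutators. ∎

## 5. Patching along the ramification

In §§5–6 we fix a central division $F$-algebra $A$ of $\ell$-power degree $d$, with class $\alpha$, and an element $f\in\mathrm{Ro}(\alpha)$. We also fix a central division $F$-algebra $B$ of degree $\ell$, with class $\beta$. Put $n=\ell d$.

The first step is to find a single affine surface that contains the centres of all places where $\alpha$ or $\beta$ survives. The construction resembles Kochen's operator.

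**Lemma 5.1.** *There are an excellent normal domain $R$ with fraction field $F$, a nonzero nonunit $t\in nR$, and $R$-orders $\mathcal A\subset A$ and $\mathcal B\subset B$, with the following properties.*

1. *Every maximal ideal of $R$ has height two and finite residue field.*
2. *There is a projective birational morphism $V\to\mathrm{Spec}\,R$, with $V$ a localization of a model, that is an isomorphism over $R[1/t]$.*
3. *The algebras $\mathcal A[1/t]$ and $\mathcal B[1/t]$ are Azumaya, and $f\in R[1/t]^*$.*
4. *If $\alpha$ or $\beta$ is nonzero over $F_v^h$ for a place $v$, then $R\subset\mathcal O_v$ and $t\in\mathfrak m_v$.*
5. *If $k$ is a number field, then $\Omega=\mathrm{Hom}(R,\mathbb R)$ is a compact one-dimensional manifold, possibly empty, and $R$ has dense image in the space of continuous real functions on $\Omega$.*

*Proof.* By Tsen's theorem there is a finite Galois extension $k'/k$ such that $Fk'$ splits $\alpha$ and $\beta$. If $k$ is a number field, take $k'$ totally imaginary.

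If $k$ is local, put $\Lambda=\mathcal O_k$. If $k$ is global, choose a nonarchimedean place $v_0$ of $k$ that splits completely in $k'$. Let $\Lambda$ be the ring of elements of $k$ that are integral at all other nonarchimedean places.

Let $h\in\Lambda[T]$ be the monic minimal polynomial of an integral generator of $k'/k$, with discriminant $\Delta$. Choose $z\in F$ transcendental over $k$ and put
$$s=\Delta^2/h(z).$$
Let $R$ be the integral closure of $\Lambda[s]$ in $F$. If $k$ is local with uniformizer $\varpi$, replace $R$ by $(1+\varpi R)^{-1}R$. Then (1) holds. A model on which $s$ defines a morphism to $\mathbb P^1$ gives $V$. Choose any orders, and then choose $t$ divisible enough for (2) and (3).

Let $v$ be as in (4). Then $k'$ has no $k$-embedding in $F_v^h$. In the global case $v$ therefore does not lie over $v_0$, so in all cases $\Lambda\subset\mathcal O_v$.

Suppose $v(h(z))>2v(\Delta)$. Then $z\in\mathcal O_v$. Since $\Delta\in(h,h')$, we get $v(h'(z))\le v(\Delta)$. Hensel's lemma then gives a root of $h$ in $F_v^h$, a contradiction. Thus $s\in\mathcal O_v$, and so $R\subset\mathcal O_v$.

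If $t$ were a unit at $v$, then $\alpha$ and $\beta$ would come from $\mathrm{Br}(\mathcal O_v^h)$. This group is zero because the residue field is algebraic over a finite field. This proves (4).

The residue field of each pole of $s$ contains a copy of $k'$, so $s$ has no real poles. Hence $\Omega$ is the whole real locus of the smooth projective curve of $F$. By Stone–Weierstrass, $R\otimes\mathbb R$ is dense in the continuous functions on $\Omega$. By strong approximation, $\Lambda$ is dense in $k\otimes_{\mathbb Q}\mathbb R$. This proves (5). ∎

Let $\hat R$ be the $t$-adic completion of $R$. By excellence it is a finite product of two-dimensional normal domains. Let $Q$ be its total ring of fractions.

**Proposition 5.2.** *The element $f$ is a reduced norm from $A\otimes_FQ$.*

The proof is a form of field patching, in the spirit of [HHK].

*Proof.* Let $Z\subset V$ be the curve $t=0$. For a closed point $P\in Z$, let $F_P=\mathrm{Frac}\,\hat{\mathcal O}_{V,P}$. Call $P$ *good* if $f$ is a reduced norm over $F_P$.

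*Step 1: we may assume that all points are good.* Apply Proposition 4.1 at the generic points $\eta$ of $Z$. By weak approximation, for every $N$ there is $a\in A^*$ with
$$f/\mathrm{Nrd}(a)\in1+t^N\mathcal O_{V,\eta}\quad\text{for all }\eta.\tag{5.1}$$
Taking $N=3$ and using Lemma 2.2, we see that only finitely many points are bad.

Blow up the bad points, and repeat. If this never stops, König's lemma gives an infinite sequence of bad points $P_i$, each lying on the exceptional curve of the previous one. The union of their local rings is the valuation ring of a place $v$ [Ab, Lemma 12]. Its henselization is the direct limit of the rings $\mathcal O_{P_i}^h$. By Proposition 3.3, $f$ is a reduced norm over $\mathrm{Frac}\,\mathcal O^h_{P_i}$ for large $i$. This is a contradiction.

*Step 2: the patches.* Choose a sheaf of orders $\mathcal E\subset A$ on $V$. After taking the reflexive hull, it is locally free. The finite $R$-module $H^1(V,\mathcal E)$ is killed by some power $t^c$, and $H^2(V,\mathcal E)=0$. So $t^c$ kills $H^1(V,\mathcal E/t^j)$ for all $j$. Put $M=2c+3$.

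For the rest of this proof we may change $f$ by a reduced norm from $A$. By (5.1), assume $f\in1+t^{M+2}\mathcal O_{V,\eta}$ for all $\eta$.

Choose a finite set $\mathcal P$ of closed points of $Z$ that meets every component of $Z$ and contains every point of $Z$ where $(f-1)/t^M$ is not regular. Then $W=Z\setminus\mathcal P$ is affine. Let $\wp$ run over the height one primes containing $t$ in the rings $\hat{\mathcal O}_{V,P}$, for $P\in\mathcal P$. Let $\hat{\mathcal O}_\wp$ be the completed localization at $\wp$. Its fraction field $F_\wp$ is 2-local. Put
$$\mathcal E_W=\varprojlim_j\Gamma(W,\mathcal E/t^j),\qquad \mathcal E_{\mathcal P}=\prod_{P\in\mathcal P}\mathcal E\otimes\hat{\mathcal O}_{V,P},\qquad\mathcal E_\partial=\prod_\wp\mathcal E\otimes\hat{\mathcal O}_\wp.$$

Excision for cohomology with support in $\mathcal P$ gives exact sequences
$$0\to H^0(V,\mathcal E/t^j)\to\mathcal E_W/t^j\oplus\mathcal E_{\mathcal P}/t^j\to\mathcal E_\partial/t^j\to H^1(V,\mathcal E/t^j)\to0.$$
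Hence
$$t^c\mathcal E_\partial\subset\mathcal E_W+\mathcal E_{\mathcal P}+t^j\mathcal E_\partial\quad\text{for all }j.\tag{5.2}$$
The theorem on formal functions gives
$$\ker(\mathcal E_W\oplus\mathcal E_{\mathcal P}\to\mathcal E_\partial)=\Gamma(V,\mathcal E)\otimes_R\hat R.\tag{5.3}$$
With $\mathcal O_V$ in place of $\mathcal E$, this kernel is $\hat R$.

*Step 3: local solutions close to 1.* For $P\in\mathcal P$, choose $a_P\in A\otimes F_P$ of reduced norm $f$. By Lemma 2.2, $f=h_\wp^d$ with $h_\wp\in1+t^M\hat{\mathcal O}_\wp$. By Lemma 4.2, $a_P^{-1}h_\wp$ is a product of commutators in $(A\otimes F_\wp)^*$.

Approximate the entries of these commutators by elements of $A\otimes F_P$, simultaneously for the finitely many $\wp$ at $P$. Multiply $a_P$ by the resulting product of commutators. We still have $\mathrm{Nrd}(a_P)=f$, and the family $(a_P)$ now defines an element
$$g\in1+t^M\mathcal E_\partial.$$

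*Step 4: factorization.* By (5.2) we can write $g\equiv1+t^{M-c}(x+y)$ modulo $t^{M+1}$, with $x\in\mathcal E_W$ and $y\in\mathcal E_{\mathcal P}$. Since $2(M-c)>M$,
$$(1+t^{M-c}x)^{-1}\,g\,(1+t^{M-c}y)^{-1}\in1+t^{M+1}\mathcal E_\partial.$$
Iterating and passing to the limit gives $g=g_Wg_{\mathcal P}$, with
$$g_W\in1+t^{M-c}\mathcal E_W,\qquad g_{\mathcal P}=(g_P)\in1+t^{M-c}\mathcal E_{\mathcal P}.$$
So $g_W$ and $(a_Pg_P^{-1})_P$ agree in $\mathcal E_\partial$.

*Step 5: gluing.* Each $a_P$ is integral at the primes $\wp$. So it has a denominator $r_P$ prime to $t$ in the factorial ring $\hat{\mathcal O}_{V,P}$. The ring $\hat{\mathcal O}_{V,P}/r_P$ is $t$-adically complete, and is finite modulo $t$. It is therefore a finite $\hat R$-algebra, of dimension at most one. Hence some non-zero-divisor $r\in\hat R$ is divisible by every $r_P$.

By (5.3), the elements $rg_W$ and $ra_Pg_P^{-1}$ glue to an element $a'\in\Gamma(V,\mathcal E)\otimes\hat R$. Likewise $f^{-1}\mathrm{Nrd}(g_W)$ and $\mathrm{Nrd}(g_P)^{-1}$ glue to an element $u\in1+t^{M-c}\hat R$. We have $\mathrm{Nrd}(a')=r^dfu$, as one checks on the patches after clearing the denominator of $f$.

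By Lemma 2.2, $u$ is a $d$-th power. So $r^du$ is the reduced norm of a scalar in $Q^*$, and $f$ is a reduced norm over $Q$. ∎

## 6. Two approximation results

**Proposition 6.1.** *For every $N\geq1$ there is $g\in\mathrm{Nrd}(\alpha)$ such that $g/f$ lies in $1+t^NR$ and is positive in every ordering of $F$.*

*Proof.* The element $t$ lies in the Jacobson radical of $\hat R$. So $\hat R[1/t]$ is a finite product of Dedekind domains, and $f$ is a unit in it. By Proposition 5.2 and (L), $f$ is the reduced norm of a matrix in $\mathrm{GL}_m(\mathcal A\otimes\hat R[1/t])$ for some $m$. Approximate this matrix $t$-adically by $a_0\in M_m(\mathcal A[1/t])$. If the approximation is close enough,
$$\mathrm{Nrd}(a_0)/f\in R[1/t]\cap(1+t^N\hat R)=1+t^NR.$$
This finishes the proof if $F$ has no ordering.

Otherwise $k$ is a number field. Let $e_1,\dots,e_r$ generate the $R$-module $M_m(\mathcal A)$. For large $j$ there is a polynomial $\Psi\in R[x_1,\dots,x_r]$ with
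$$f^{-1}\mathrm{Nrd}\Big(a_0+t^j\sum x_ie_i\Big)=1+t^N\Psi(x_1,\dots,x_r).$$

Over $\Omega'=\Omega\setminus\{t=0\}$, consider the locally trivial bundle whose fibre at $y$ is
$$\{a\in M_m(\mathcal A)\otimes_{R,y}\mathbb R:\ \mathrm{Nrd}(a)/f(y)>0\}.$$
Where $A$ splits, the fibre is a component of a real general linear group. Where $A$ does not split, $(f)\cup\alpha=0$ forces $f(y)>0$, and the fibre is a quaternionic general linear group. So all fibres are nonempty and path connected.

The matrix $a_0$ gives a section on a punctured neighbourhood of the zeros of $t$. Since the base has dimension one, there is a continuous section $a_\infty$ on $\Omega'$ that agrees with $a_0$ near those zeros. Write $a_\infty=a_0+t^j\sum\phi_ie_i$, where the $\phi_i$ are continuous on $\Omega$ and vanish near the zeros of $t$. Then $1+t^N\Psi(\phi_1,\dots,\phi_r)$ is positive on the compact space $\Omega$.

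By Lemma 5.1(5) we may replace the $\phi_i$ by elements $x_i\in R$ and keep positivity. Take $g=\mathrm{Nrd}(a_0+t^j\sum x_ie_i)$. By the Artin–Lang theorem, $g/f$ is positive in every ordering. ∎

Put $R_0=(1+tR)^{-1}R$.

**Proposition 6.2.** *Let $f'\in1+t^5R$ be a reduced norm from $B$. Then $f'=\mathrm{Nrd}(\mu)$ for some $\mu\in1+t^3(\mathcal B\otimes R_0)$.*

*Proof.* Let $R^h$ be the henselization of $R$ along $t$. It is a normal noetherian ring, faithfully flat and ind-étale over $R_0$, and $R^h/t^j=R/t^j$. The ring $T_0=R_0[1/t]$ is a Dedekind domain, and $T=R^h[1/t]$ is a finite product of Dedekind domains.

Write $\mathcal B_{T_0}$ and $\mathcal B_T$ for the base changes of $\mathcal B$. The subgroups $t^j(\mathcal B\otimes R^h)$ define a ring topology on $\mathcal B_T$, in which $\mathcal B_{T_0}$ is dense.

By (L), there is $\rho\in K_1(\mathcal B_{T_0})$ of reduced norm $f'$. By Lemma 2.2, $f'=h^\ell$ with $h\in1+t^3R^h$. The class $\rho_T-[h]$ has reduced norm 1, so by (W) it vanishes over the total ring of fractions of $T$. By (L),
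$$\rho_T-[h]=i_*[c],\qquad c\in(\mathcal B_T/I\mathcal B_T)^*,$$
where $I$ is a product of distinct maximal ideals of $T_0$. Here we use that every maximal ideal of $T$ lies over a maximal ideal of $T_0$, and that $T/IT$ is a product of fields.

Choose an idempotent $e\in M_2(T_0)$ whose image is isomorphic to $I$. Lift $c$ and $c^{-1}$ to $\tilde c,\tilde c'\in\mathcal B_T$. Choose $c_0\in\mathcal B_{T_0}$ so close to $\tilde c$ that $\varepsilon=\tilde c'(c_0-\tilde c)$ and all entries of $e\varepsilon$ lie in $t^3(\mathcal B\otimes R^h)$.

Then $1+\varepsilon$ is a unit, and $c_0\equiv c(1+\varepsilon)$ modulo $I$. By faithful flatness, $c_0$ is a unit in $\mathcal B_{T_0}/I\mathcal B_{T_0}$. Put
$$\rho'=\rho-i_*[c_0]\in K_1(\mathcal B_{T_0}).$$
This class still has reduced norm $f'$.

Left multiplication by $1+\varepsilon$ is an automorphism of the projective resolution $I\mathcal B_T\to\mathcal B_T$ of $\mathcal B_T/I\mathcal B_T$. Therefore
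$$\rho'_T=[h]-i_*[1+\varepsilon]=[h]-[1+\varepsilon]+[1+e\varepsilon].$$
So for all large $m$, the class $\rho'_T$ is represented by a matrix $\nu\in1+t^3M_m(\mathcal B\otimes R^h)$.

Represent $\rho'$ by $\mu_1\in\mathrm{GL}_m(\mathcal B_{T_0})$. After increasing $m$, we have $\nu=\mu_1E$, where $E$ is a product of elementary matrices over $\mathcal B_T$. Approximate each factor of $E$ by an elementary matrix over $\mathcal B_{T_0}$. This gives a matrix of reduced norm exactly $f'$ in
$$M_m(\mathcal B_{T_0})\cap\big(1+t^3M_m(\mathcal B\otimes R^h)\big)=1+t^3M_m(\mathcal B\otimes R_0).$$

Since $t$ lies in the Jacobson radical of $\mathcal B\otimes R_0$, Gaussian elimination reduces this matrix by elementary operations to a diagonal matrix with entries in $1+t^3(\mathcal B\otimes R_0)$. Let $\mu$ be the product of these entries. ∎

## 7. Proofs of Theorems A and B

**Proposition 7.1.** *Let $f\in\mathrm{Ro}(\alpha)$. Let $\beta\in\mathrm{Br}(F)$ have index $\ell$ and be nonzero over every real closure of $F$, if there are any. Then there are a splitting field $L$ of $\beta$ of degree $\ell$ and an element $\mu\in\mathrm{Ro}(\alpha_L)$ such that*
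$$f\cdot N_{L/F}(\mu)\in\mathrm{Nrd}(\alpha).$$

*Proof.* Use the notation of §§5–6. Proposition 6.1 gives $g\in\mathrm{Nrd}(\alpha)$ such that $f'=g/f$ lies in $1+t^5R$ and is positive in every ordering.

Let $v$ be a place of $F$. Either $\beta$ vanishes over $F_v^h$, or $f'$ is an $\ell$-th power there by Lemmas 5.1(4) and 2.2. So $(f')\cup\beta=0$ by Lemma 2.1, and $f'$ is a reduced norm from $B$ by (MS).

Take $\mu$ as in Proposition 6.2, and let $L$ be a maximal subfield of $B$ containing it. Then $N_{L/F}(\mu)=f'$, and $(\mu-1)/t^3$ is integral over $R_0$. The field $L$ has no ordering, because it splits $\beta$.

Let $w$ be a place of $L$ such that $\alpha$ is nonzero over $L_w^h$. Apply Lemma 5.1(4) to the restriction of $w$ to $F$. We get $R_0\subset\mathcal O_w$ and $t\in\mathfrak m_w$. Hence $\mu\in1+t^3\mathcal O_w$, and $\mu$ is an $n$-th power in $L_w^h$. Thus $(\mu)\cup\alpha_L$ vanishes at every place of $L$. By Lemma 2.1 it is zero. ∎

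**Proof of Theorem A.** For $\beta$ as in Proposition 7.1, the theorem holds for $\alpha$ if it holds for $\alpha_L$ for all splitting fields $L$ of $\beta$ of degree $\ell$.

We may assume $\mu_\ell\subset F$. If $F$ has an ordering, then $\ell=2$, and we take $\beta=(-1,-1)$. This reduces us to fields without orderings.

Let $\alpha$ have order $\ell^e>1$. By (MS), write $\ell^{e-1}\alpha=\beta_1+\dots+\beta_r$ as a sum of symbols, with $r$ minimal. Over any splitting field of $\beta_r$, either $e$ decreases, or $e$ is unchanged and $r$ decreases. The theorem follows by lexicographic induction on $(e,r)$, over all such fields $F$ at once. ∎

**Proof of Theorem B.** The class $(f)\cup[A]$ vanishes over each of the fields in the hypothesis. It is zero by (K4) in case 1. In case 2 all its residues on a model vanish, so it is zero by (K3). Apply Theorem A. ∎

## 8. Finite generation

Let $k$ be a number field or a $p$-adic field, and let $F=k(C)$. Let $A$ be a central simple $F$-algebra of arbitrary degree $n$. Let $U\subset C$ be a nonempty open set over which $A$ extends to an Azumaya algebra $\mathcal A$. Put
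$$D_U=\{f\in F^*:\ \mathrm{ind}(\mathcal A_x)\text{ divides }\mathrm{ord}_x(f)\text{ for all closed }x\in U\}.$$

**Proposition 8.1.** *The group $D_U/k^*\mathrm{Nrd}(A^*)$ is finite.*

*Proof.* For $f\in D_U$, the residue of $(f)\cup[A]$ at $x\in U$ is $\pm\mathrm{ord}_x(f)[\mathcal A_x]=0$. If $k$ is $p$-adic, this class therefore comes from the finite group $H^3(U,\mu_n^{\otimes2})$, and Theorem A finishes the proof.

Let $k$ be a number field. Choose a principal ring of $S$-integers $\mathcal O_S$ in which $n$ is invertible. Take $S$ so large that $U$ extends to a smooth curve $\mathcal U/\mathcal O_S$ with geometrically integral fibres, and that $\mathcal A$ extends to an Azumaya algebra on $\mathcal U$.

After multiplying $f$ by an element of $k^*$, its divisor on $\mathcal U$ has no vertical component. Then $(f)\cup[A]$ lies in the group $H^3_{\rm nr}(\mathcal U)$ of classes in $H^3(F,\mu_n^{\otimes2})$ with no residue on $\mathcal U$. The coniveau spectral sequence gives an exact sequence
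$$H^3(\mathcal U,\mu_n^{\otimes2})\to H^3_{\rm nr}(\mathcal U)\to CH_0(\mathcal U)/n.$$
The first group is finite. The last is finite because $CH_0$ of a scheme of finite type over $\mathbb Z$ is finitely generated [KS]. Apply Theorem A. ∎

**Proof of Theorem C(1).** Let $Y$ be the generic fibre. Consider the localization sequence
$$A_0(Y,K_1)\xrightarrow{\partial}\bigoplus_{x\in C}CH_0(X_x)\to CH_0(X)\to0.$$
The first group is $H^{\dim Y}(Y,\mathcal K_{\dim Y+1})$. It is generated by pairs $(y,z)$, with $y$ a closed point of $Y$ and $z\in F(y)^*$.

By [MS92], the transfer maps identify $A_0(Y,K_1)$ with $K_1(A)$, over any field and for any index. In particular, every element is represented by a single pair $(y,z)$, since every element of a division algebra lies in a maximal subfield. Also $q_*\circ\partial=\mathrm{div}\circ\mathrm{Nrd}$.

We claim that $\deg:CH_0(X_x)\to\mathbb Z$ is injective for every $x$, including the singular fibres. Base change to $\mathcal O=\mathcal O^h_{C,x}$, with fraction field $K$. As $X_{\mathcal O}$ is regular, each closed point of $X_x$ lies on a regular closed subscheme that is local, finite and flat over $\mathcal O$. A uniformizer of this subscheme has the given point as its boundary. So $\partial:A_0(Y_K,K_1)\to CH_0(X_x)$ is onto.

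Thus every class in $CH_0(X_x)$ is the boundary of a single pair $(y,z)$. Because $K$ is henselian, this boundary is the valuation of $z$ times a nonzero effective cycle. If its degree is zero, it is zero. This proves the claim.

It follows that a zero-cycle $\zeta$ on $X$ with $q_*\zeta\in\mathrm{div}(\mathrm{Nrd}A^*)$ is rationally equivalent to zero.

Choose $U$ such that $X_U$ is the Severi–Brauer scheme of $\mathcal A$. If a zero-cycle $\zeta$ represents an element of $CH_0(X/C)$, then $q_*\zeta=\mathrm{div}(f)$ with $f\in D_U$, and $f$ is unique up to $k^*$. So $CH_0(X/C)$ is a subquotient of $D_U/k^*\mathrm{Nrd}(A^*)$, and is finite. For a number field, $CH_0(C)$ is finitely generated by the Mordell–Weil theorem. ∎

**Proof of Theorem C(2).** By (L), the kernel of the rank map on $K_0(U,\mathcal A)$ is
$$\Big(\bigoplus_{x\in U}\mathrm{ind}(\mathcal A_x)\mathbb Z\Big)\Big/\mathrm{div}(\mathrm{Nrd}A^*),$$
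where $A$ now denotes the generic fibre of $\mathcal A$. This group maps to $\mathrm{Pic}(U)$, which is finitely generated. The kernel of that map is a quotient of $D_U/k^*\mathrm{Nrd}(A^*)$, which is finite. ∎

**Proof of Theorem C(3).** Let $X$ be the Severi–Brauer scheme of an Azumaya algebra $\mathcal A$ of degree $n$ on $C$. By Quillen [Qu, §8],
$$K_0(X)\cong\bigoplus_{i=0}^{n-1}K_0(C,\mathcal A^{\otimes i}).$$
This is finitely generated by part 2. So it suffices to control the kernel $N_d$ of the surjection $CH^d(X)\to\mathrm{gr}^dK_0(X)$, for the filtration by codimension of support.

The group $N_d$ is killed by $(d-1)!$ [Fu, Example 15.3.6]. A maximal subfield of the division algebra of $A$ gives a finite flat cover $C'\to C$ of degree $\mathrm{ind}\,A$. Then $X\times_CC'$ is a projective bundle over a smooth curve, and the corresponding kernel for it is zero. By transfer, $\mathrm{ind}\,A$ also kills $N_d$.

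Hence $N_d=0$ if no prime smaller than $d$ divides $\mathrm{ind}\,A$. This includes $d\le2$. The case $d=\dim X$ is part 1.

It remains to show $N_3=0$, and we may assume $n\ge3$. In the Brown–Gersten–Quillen spectral sequence, global units are permanent cycles. So $N_3$ is the image of
$$d_2:H^1(X,\mathcal K_2)\to CH^3(X).$$
We show that every class in $H^1(X,\mathcal K_2)$ comes from $K_1(X)$. There is an exact sequence
$$\bigoplus_x\kappa(x)^*\to H^1(X,\mathcal K_2)\to H^1(Y,\mathcal K_2)\to\bigoplus_xCH^1(X_x).$$
Classes from the first term come from the groups $K_1(X_x)$ by push-forward, so $d_2$ kills them.

Extension of scalars embeds $H^1(Y,\mathcal K_2)$ in $H^1(Y_{\bar F},\mathcal K_2)=\bar F^*$, with image $\{c\in F^*:(c)\cup[A]=0\}$ [Me]. Geometrically, the boundary of $c$ at $x$ is $\pm\mathrm{ord}_x(c)$ times the hyperplane class. So if $c$ comes from $H^1(X,\mathcal K_2)$, then $c\in k^*$.

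By Theorem A and (L), such a $c$ is the reduced norm of some $z\in K_1(C,\mathcal A)$. Let $\Phi:K_1(C,\mathcal A)\to K_1(X)$ be Quillen's map defined by the tautological bundle, and put $w=q^*[c]-\Phi(z)$. On $Y_{\bar F}=\mathbb P^{n-1}$ the class $w$ restricts to
$$[c]\cdot(1-[\mathcal O(-1)]).$$

Hence $w$ vanishes at the generic point of $X$. It defines a permanent cycle in $H^1(X,\mathcal K_2)$ whose image in $H^1(Y,\mathcal K_2)$ is $c$. Thus $d_2=0$ and $N_3=0$. ∎

## References

- [Ab] S. Abhyankar, *On the valuations centered in a local domain*, Amer. J. Math. 78 (1956).
- [CPS] J.-L. Colliot-Thélène, R. Parimala, V. Suresh, *Patching and local-global principles for homogeneous spaces over function fields of p-adic curves*, Comment. Math. Helv. 87 (2012).
- [CR] J.-L. Colliot-Thélène, W. Raskind, *Groupe de Chow de codimension deux des variétés définies sur un corps de nombres: un théorème de finitude pour la torsion*, Invent. Math. 105 (1991).
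- [Fr] E. Frossard, *Groupe de Chow de dimension zéro des fibrations en variétés de Severi–Brauer*, Compositio Math. 110 (1998).
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [GA] C. D. González-Avilés, *Algebraic cycles on Severi–Brauer schemes of prime degree over a curve*, arXiv:math/0701861.
- [Gi] P. Gille, *Décomposition de Bruhat–Tits et principe de Hasse*, J. reine angew. Math. 518 (2000).
- [Gr] M. Gros, *0-cycles de degré 0 sur les surfaces fibrées en coniques*, J. reine angew. Math. 373 (1987).
- [GS] P. Gille, T. Szamuely, *Central Simple Algebras and Galois Cohomology*, Cambridge Univ. Press, 2006.
- [HHK] D. Harbater, J. Hartmann, D. Krashen, *Applications of patching to quadratic forms and central simple algebras*, Invent. Math. 178 (2009).
- [Hu] Y. Hu, *Reduced norms of division algebras over complete discrete valuation fields of local-global type*, arXiv:1902.06534.
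- [HW] Y. Hu, Z. Wu, *On the Rost divisibility of henselian discrete valuation fields of cohomological dimension 3*, arXiv:1904.03635.
- [JW] B. Jacob, A. Wadsworth, *Division algebras over Henselian fields*, J. Algebra 128 (1990).
- [Ka79], [Ka80] K. Kato, *A generalization of local class field theory by using K-groups I, II*, J. Fac. Sci. Univ. Tokyo Sect. IA 26 (1979), 27 (1980).
- [Ka82] K. Kato, *Galois cohomology of complete discrete valuation fields*, Lecture Notes in Math. 967 (1982).
- [Ka86] K. Kato, *A Hasse principle for two dimensional global fields*, with an appendix by J.-L. Colliot-Thélène, J. reine angew. Math. 366 (1986).
- [KS] K. Kato, S. Saito, *Global class field theory of arithmetic schemes*, Contemp. Math. 55 (1986).
- [Li] Q. Liu, *Algebraic Geometry and Arithmetic Curves*, Oxford Univ. Press, 2002.
- [Ma] H. Matsukawa, *Twisted K-theory and reduced norms over global and higher local fields*, arXiv:2611.29825.
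- [Me] A. Merkurjev, *The group $H^1(X,K_2)$ for projective homogeneous varieties*, St. Petersburg Math. J. 7 (1996).
- [MS82] A. Merkurjev, A. Suslin, *K-cohomology of Severi–Brauer varieties and the norm residue homomorphism*, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
- [MS92] A. Merkurjev, A. Suslin, *The group of $K_1$-zero-cycles on Severi–Brauer varieties*, Nova J. Algebra Geom. 1 (1992).
- [PP] R. Parimala, R. Preeti, *Hasse principle for classical groups over function fields of curves over number fields*, J. Number Theory 101 (2003).
- [PPS] R. Parimala, R. Preeti, V. Suresh, *Local-global principle for reduced norms over function fields of p-adic curves*, Compositio Math. 154 (2018).
- [Qu] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341 (1973).
- [Se] J.-P. Serre, *Galois Cohomology*, Springer, 1997.
- [Su] A. Suslin, *Algebraic K-theory and the norm-residue homomorphism*, J. Soviet Math. 30 (1985).
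- [Wa] S. Wang, *On the commutator group of a simple algebra*, Amer. J. Math. 72 (1950).
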